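\documentclass[smallextended,numbook]{svjour3}
\usepackage{amsmath,amssymb}
\smartqed
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\mi{\mathrm{i}}
\def\R{\mathbb{R}}

\begin{document}
\title{Stable perfectly matched layers for arbitrary anisotropic elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\abstract{Linear hyperbolic systems with constant coefficients are considered, among them elastodynamics with an arbitrary elasticity tensor. If the phase and group velocities of some wave point to opposite sides of an artificial boundary, then the classical perfectly matched layer is exponentially unstable. We construct a plane layer that is perfectly matched, local and stable for every such medium. It is given by an explicit rational function of the propagation matrix, and it damps each wave in proportion to its normal group velocity, at a rate that does not degenerate at high or low frequency. The analysis rests on a positivity property of this function on the outgoing sheets of the characteristic variety. The positivity yields a coercivity estimate in the Laplace domain, which passes to the time domain and to full discretizations, for every absorption profile. The error of the truncated layer decays faster than any power of the total absorption for smooth data, and exponentially if the characteristics are simple. Corners are not treated.}

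\section{Introduction}

An absorbing layer is called perfectly matched if waves of all frequencies and directions enter it without reflection. Since the work of B\'erenger \cite{Ber}, such layers have been the standard tool for truncating unbounded domains. In anisotropic media they can fail. B\'ecache, Fauqueux \& Joly \cite{BFJ} showed that the layer has exponentially growing solutions whenever the medium carries a \emph{backward wave}, that is, a wave whose phase and group velocities have normal components of opposite sign. This happens for quite ordinary elastic crystals.

Remedies are known for particular equations. There are changes of variables for ellipsoidal slowness surfaces (Hu \cite{Hu}, Demaldent \& Imperiale \cite{DI}), frequency-dependent stretchings for dispersive media (B\'ecache, Joly \& Vinoles \cite{BJV}, B\'ecache \& Kachanovska \cite{BK}), a frequency shift that helps for some elastic materials (Appel\"o \& Kreiss \cite{AK}), and modal corrections at a fixed frequency (Bonnet-Ben Dhia, Chambeyron \& Legendre \cite{BCL}). Other layers gain robustness by giving up perfect matching (Meza-Fajardo \& Papageorgiou \cite{MP}, Appel\"o \& Colonius \cite{AC}, Halpern, Petit-Bergez \& Rauch \cite{HPR}). Whether a general anisotropic medium admits a layer that is both perfectly matched and stable has, as far as we know, remained open since \cite{BFJ}; see Joly \cite{Jol}, Duru \& Kreiss \cite{DK} and Halla, Kachanovska \& Wess \cite{HKW} for accounts of the problem.

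This paper gives a positive answer for plane layers, the setting in which the instability was found. The construction makes no assumption on the shape of the slowness surface or on the multiplicity of the characteristics. It covers elastodynamics with any elasticity tensor, Maxwell's equations in anisotropic dielectrics, and all first-order hyperbolic systems for which the interface is non-characteristic.

The closest earlier work is that of Hagstrom \cite{Hag} and of Appel\"o, Hagstrom \& Kreiss \cite{AHK}. They obtain perfect matching for general systems by changing the exponent $\lambda$ of each mode into $\lambda+\sigma g$, and we adopt this starting point. With their scalar operators $g$ is affine in $\lambda$, and stability has to be examined for each medium. We shall see that an affine $g$ cannot work in general. Our $g$ is a polynomial of higher degree in $\lambda$, built from the group velocity.

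The use of coercivity for the discretization in Section 5 follows Banjai, Lubich \& Sayas \cite{BLS}. They prove that a Calder\'on operator has positive real part in the Laplace domain, carry this sign to the time domain by a Herglotz theorem, and observe that Galerkin methods and convolution quadrature inherit it. There the positive operator is supplied by Green's formula. Here it has to be designed: we prescribe the real part of $g$ on the imaginary axis and complete it to a causal rational function. Herglotz functions have been used for layers in dispersive media in \cite{BJV,BK}, where they enter as scalar stretching factors.

Section 2 describes the systems and gives a Herglotz principle for algebraic functions. In Section 3 we define $g$ and prove its positivity, which is the central step. Section 4 writes the layer as a system of differential equations. In Section 5 we derive coercivity, and from it stability for every absorption profile, in continuous and in fully discrete form (Theorems \ref{thm:stab} and \ref{thm:disc}). Section 6 treats the truncated layer. The final result, Theorem \ref{thm:err}, gives for simple characteristics an exponential error bound of the kind obtained by Diaz \& Joly \cite{DJ} for the acoustic equation.

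The scope is limited in three respects. Stability is meant in the weak sense of \cite{BFJ}: at most polynomial growth in time, with a finite loss of derivatives. The truncated layer is analysed for a homogeneous medium. Corners, where layers of different directions meet, remain open. We have also not tried to minimize the number of auxiliary fields, and we make no claim about practical efficiency.

\section{Preparation: Hyperbolic systems and a Herglotz principle}

\subsection{Systems in normal form}

We write points of space as $(x,y)\in\R\times\R^{d-1}$, with $x$ normal to the layer, and consider causal solutions of
\begin{equation}\label{sys}
\partial_x U+M(\partial_t,\partial_y)U=F .
\end{equation}
The following hypothesis is assumed throughout.

\medskip\noindent
{\bf (H)} \emph{The entries of the $N\times N$ matrix $M(s,\eta)$ are polynomials in $s$, $s^{-1}$ and $\eta$. The determinant $P(s,\lambda,\eta)=\det(\lambda-M(s,\eta))$ is a real homogeneous polynomial of degree $N$ with $P(1,0,0)\ne0$, and}
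\[
P(s,\mi\xi,\mi k)\neq0\qquad\text{for }\Re s>0,\quad(\xi,k)\in\R\times\R^{d-1}.
\]

Our main example is elastodynamics with unit density,
\[
\partial_t^2u=\sum_{j,l=1}^d C_{jl}\,\partial_j\partial_lu+f,\qquad \partial_1=\partial_x,\quad C_{jl}=C_{lj}^T ,
\]
with non-negative strain energy and positive definite acoustic tensor. Put $A=C_{11}$, $B=\sum_{l>1}C_{1l}\eta_l$ and $W=\sum_{j,l>1}C_{jl}\eta_j\eta_l$. The vector $U=(u,\tau)$ of displacement and traction $\tau=A\partial_xu+B(\partial_y)u$ satisfies \eqref{sys} with $F=(0,-f)$ and the Stroh matrix
\[
M=\begin{pmatrix}A^{-1}B&-A^{-1}\\ W-s^2-B^TA^{-1}B\ &\ B^TA^{-1}\end{pmatrix}.
\]
Here $P=\det A^{-1}\det(\lambda^2A-\lambda(B+B^T)+W-s^2)$, so that (H) holds.

A real hyperbolic system $\partial_tU+A\partial_xU+\sum_jB_j\partial_{y_j}U=f$ with invertible $A$ satisfies (H) with $M=A^{-1}(s+\sum_j B_j\eta_j)$. For Maxwell's equations with constant symmetric positive definite material tensors, one eliminates the two normal field components. This introduces $s^{-1}$, and $P$ is a multiple of the Fresnel quartic.

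After Laplace transformation in $t$ and Fourier transformation in $y$ we have $\eta=\mi k$, and we set
\[
\gamma=\Re s,\qquad R=|s|+|k|,\qquad \Lambda=\frac{1+R}{\min(1,\gamma)} .
\]
A quantity is \emph{polynomially bounded} if its norm is at most $C\Lambda^\mu$ for $\Re s>0$. The positive constants $C$, $c$ and the integer $\mu$ may change from line to line.

\subsection{Outgoing and incoming roots}

Let $p$ be the product of the distinct irreducible factors of $P$, normalized to be monic in $\lambda$, and let $n$ be its degree. By a \emph{root} we mean a zero $\lambda$ of $p(s,\cdot,\mi k)$. The roots are the eigenvalues of $M(s,\mi k)$. They satisfy $|\lambda|\le CR$ and belong to the modes $e^{st-\lambda x+\mi k\cdot y}$.

For $\Re s>0$ a root is \emph{outgoing} if $\Re\lambda>0$ and \emph{incoming} if $\Re\lambda<0$. For imaginary $s$ we use these words for limits of outgoing and incoming roots, with $k$ fixed. At a propagating mode $s=\mi\omega$, $\lambda=\mi\xi$ with $\partial_sp\ne0$, the normal group velocity is the real number
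\[
v=\frac{d\omega}{d\xi}=-\frac{\partial_\lambda p}{\partial_sp}.
\]

\begin{lemma}\label{lem:roots}
There are constants $c_*,c_0>0$ such that the following holds.
\begin{enumerate}
\item For $\Re s>0$, every root satisfies $|\Re\lambda|\ge c\,\gamma^n/R^{n-1}$.
\item If $s$ is imaginary and $\lambda$ is a root, then so is $-\bar\lambda$.
\item Let $\Re s\ge0$, $s\neq0$ and $|s|\ge c_*|k|$. Then outgoing roots satisfy $\Re(\lambda/s)\ge c_0$ and incoming roots satisfy $\Re(\lambda/s)\le-c_0$. If moreover $s$ is imaginary, then all roots are imaginary.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H) and homogeneity, all zeros of $p(\cdot,\mi\xi,\mi k)$ are imaginary. With $\xi=\Im\lambda$ this gives
\[
c\,\gamma^n\le|p(s,\mi\xi,\mi k)|\le|\Re\lambda|\,(CR)^{n-1},
\]
which is the first statement. The second holds because $p$ is real and homogeneous.

The zeros $z$ of $p(1,\cdot,0)$ are non-zero. They are also real, since otherwise $zs$ would be an imaginary root for $k=0$ and some $s$ with $\Re s>0$. Now $\lambda/s$ is a zero of $p(1,\cdot,\mi k/s)$, and hence $|\Re(\lambda/s)|\ge c_0$ if $c_*$ is large. For $\Re s>0$, move $s$ along the circle $|s|=\mathrm{const}$ to the real axis and follow the root continuously. Neither $\Re\lambda$ nor $\Re(\lambda/s)$ vanishes on the way, and at the end they have the same sign. The inequalities follow, and they extend to imaginary $s$ by continuity.

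If $s$ were imaginary and $\Re\lambda\ne0$, then one of $\lambda$ and $-\bar\lambda$ would be outgoing and the other incoming. This is impossible, because both give the same value of $\Re(\lambda/s)$.
\qed\end{proof}

We call $p$ \emph{strictly hyperbolic} if $\partial_sp\ne0$ at all its real zeros other than the origin. Since repeated factors have been removed, this includes isotropic elasticity. By Euler's identity the zeros of $p(1,\cdot,0)$ are then simple, and we take $c_*$ so large that all roots are simple for $|s|\ge c_*|k|$, $s\neq0$.

\subsection{A Herglotz principle on the outgoing sheets}

A rational function has non-negative real part in the right half-plane if it is analytic there and bounded at infinity, has non-negative real part on the imaginary axis, and has only simple poles with positive residues on the axis. We need this classical fact for functions of the outgoing roots.

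\begin{lemma}\label{lem:herglotz}
Fix $k$. Let $f(s,\lambda)$ be a polynomial in $\lambda$ whose coefficients are rational in $s$, with no poles in $\Re s>0$ and at most simple poles on the imaginary axis. Let $f$ be bounded on the roots as $|s|\to\infty$, $\Re s>0$. Assume that for every imaginary $s_0$ and every outgoing root $\lambda_0$ at $s_0$,
\begin{enumerate}
\item $\Re f(s_0,\lambda_0)\ge0$ if $s_0$ is not a pole,
\item the residue of $f(\cdot,\lambda_0)$ at $s_0$ is real and non-negative if $s_0$ is a pole.
\end{enumerate}
Then $\Re f(s,\lambda)\ge0$ for $\Re s>0$ and all outgoing roots $\lambda$.
\end{lemma}

\begin{proof}
The number of outgoing roots, counted with multiplicity, is constant in $\Re s>0$. Let $\phi(s)$ be the maximum of $-\Re f(s,\lambda)$ over these roots. This function is continuous. Away from finitely many points the roots are locally analytic in $s$, so that $\phi$ is a maximum of harmonic functions. Hence $\phi$ is subharmonic, the exceptional points being removable by continuity.

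By condition 1, $\limsup\phi\le0$ at every point of the axis that is not a pole. Near a pole $s_0$, each outgoing root lies within $C|s-s_0|^{1/n}$ of an outgoing root at $s_0$. Condition 2 then gives $\phi(s)\le C|s-s_0|^{-1+1/n}$.

Choose $1-1/n<\theta<1$ and let
\[
b(s)=\Re\Bigl(s^{1/2}+\sum_{s_0}(s-s_0)^{-\theta}\Bigr),
\]
where the sum is over the poles on the axis. This harmonic function is at least $c\,(|s|^{1/2}+\sum|s-s_0|^{-\theta})$. The maximum principle yields $\phi\le\varepsilon b$ for every $\varepsilon>0$.
\qed\end{proof}

\subsection{Return to the time domain}

For a causal function $F$, let $\|F\|_{\mu,T}$ be the $L_2$ norm of $\partial_t^\mu(1-\Delta_y)^{\mu/2}F$ over space and $0<t<T$. Here $F$ is extended by zero to $t<0$ before differentiation. The next lemma is the usual Plancherel argument, as in \cite[Section 2]{BLS}.

\begin{lemma}\label{lem:time}
Let $\mathcal A(s,k)$ be a polynomially bounded family of operators on an $L_2$ space in $x$, analytic in $\Re s>0$ and continuous in $k$. If $\|\mathcal A\|\le\vartheta\Lambda^\mu$ on a line $\Re s=\gamma\ge1/T$, then the associated causal convolution operator satisfies
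\[
\|\mathcal AF\|_{0,T}\le C\,\vartheta\,e^{\gamma T}(1+T)^{2\mu}\,\|F\|_{\mu,T}.
\]
\end{lemma}

\begin{proof}
On this line $\Lambda\le(1+T)^2|s|(1+|k|)$. Apply Plancherel's formula with the weight $e^{-2\gamma t}$ to $\partial_t^\mu(1-\Delta_y)^{\mu/2}F$. By causality, this function may be replaced by zero for $t>T$.
\qed\end{proof}

\section{Absorption symbol in the frequency domain}

\subsection{Definition of the symbol}

The layer will change the exponent $\lambda$ into $\lambda+\sigma g(s,\lambda)$, and we want $\Re g$ to have the sign of the group velocity. Let $r=\lceil n/2\rceil$ and $\nu=2r-n+1$, and define the real homogeneous polynomial of degree $4r$
\[
h(s,\lambda,\eta)=-(s^2+\lambda^2+\eta\cdot\eta)^\nu\;\partial_\lambda p\;\partial_sp .
\]
It is real at imaginary arguments. At a propagating mode with $\partial_sp\neq0$ we have
\begin{equation}\label{hv}
h(\mi\omega,\mi\xi,\mi k)=(\omega^2+\xi^2+|k|^2)^\nu\,|\partial_sp|^2\,v .
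\end{equation}
So $h$ has the desired sign. It must be divided by a causal symbol of the same degree without losing that sign.

Fix a reference frequency $\alpha>0$ and speeds $2c_*\le c_1<\dots<c_r$. With $Q'=\partial_sQ$, put
\[
Q=\prod_{j=1}^r\bigl(s^2+c_j^2|k|^2\bigr),\qquad
Z=\frac{Q'}{Q}=\sum_{j=1}^r\Bigl(\frac1{s-\mi c_j|k|}+\frac1{s+\mi c_j|k|}\Bigr),
\]
\[
Q_1=Q+\alpha Q',\qquad Q_2=(\alpha+s)Q+|k|^2Q',\qquad\kappa=\alpha+\frac{|k|^2}{\alpha}\ \ge\ 2|k| .
\]
The \emph{absorption symbol} is
\begin{equation}\label{g}
g(s,\lambda)=\frac{h}{QQ_1}+\frac{\alpha\,h}{QQ_2}+K\kappa\,\frac{Z}{s}\,\lambda ,
\end{equation}
with a constant $K$ to be chosen large. We suppress the dependence on $k$.

The first term absorbs the frequencies above $\alpha$, and the second those below. Their poles on the imaginary axis have residues of the wrong sign. The third term is a lossless stretching, which corrects these residues and also controls the evanescent modes. It can do so because the speeds $c_j$ place all these poles near normal incidence, where there are no backward waves. The polynomial $Q+\alpha Q'$ is familiar from Nuij \cite{Nui}, and the use of interlacing polynomials to prescribe a real part is classical in network synthesis.

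Writing $Y_1=\alpha Z$ and $Y_2=(s+|k|^2Z)/\alpha$, we have
\begin{equation}\label{g2}
g=\frac h{Q^2}\,\Psi+K\kappa\,\frac Zs\,\lambda,\qquad\Psi=\frac1{1+Y_1}+\frac1{1+Y_2}.
\end{equation}
The functions $Z$, $Y_1$ and $Y_2$ have positive real part for $\Re s>0$ and are imaginary on the imaginary axis. Thus $|1+Y_i|\ge1$ and $|\Psi|\le2$ for $\Re s\ge0$. For $k\ne0$ the zeros of $Q$ are simple, and it follows that $Q_1$ and $Q_2$ have no zeros in $\Re s\ge0$. Since $Z/s=\sum_j2/(s^2+c_j^2|k|^2)$, the only poles of $g$ in the closed right half-plane are simple poles at $\pm\mi c_j|k|$.

In this section all constants are independent of $\alpha$.

\subsection{Values on the imaginary axis}

\begin{lemma}\label{lem:axis}
Let $K$ be sufficiently large, $k\ne0$ and $s=\mi\omega$, and let $\lambda$ be a root.
\begin{enumerate}
\item If $Q\ne0$ and $\lambda$ is imaginary, then
\[
\Re g=w\,h\qquad\text{with}\qquad w=\frac1{|Q_1|^2}+\frac{\alpha^2}{|Q_2|^2}\ \ge\ c\,R^{-4r}.
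\]
For $|\omega|\le c_*|k|$ we also have $w\le CR^{-4r}$. If $\lambda$ is outgoing, then $h\ge0$.
\item If $\Re\lambda>0$, then $Q\neq0$ and $\Re g\ge\Re\lambda/|k|$.
\item If $Q=0$ and $\lambda$ is outgoing, then the residue of $g(\cdot,\lambda)$ at $s$ is real and at least $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\lambda$ be imaginary. Then $h$, $Q$ and $Z/s$ are real, so that the last term in \eqref{g2} is imaginary. As $\Re(1+Y_i)^{-1}=|1+Y_i|^{-2}$, we obtain the formula for $w$. From
\[
|Q_1|^2\le CR^{4r-2}(R^2+\alpha^2),\qquad|Q_2|^2\le CR^{4r}(\alpha^2+R^2)
\]
we get the lower bound. For $|\omega|\le c_*|k|$ we have $Q\ge cR^{2r}$, and $w\le2/Q^2$ gives the upper bound.

If $\partial_\lambda p=0$, then $h=0$. Otherwise $\lambda$ lies on an analytic branch $\lambda(s)$ with real derivative $-\partial_sp/\partial_\lambda p$ at $\mi\omega$. This branch is never imaginary for $\Re s>0$. So if $\lambda$ is outgoing, then $\Re\lambda(\mi\omega+\gamma)>0$ for small $\gamma>0$. Hence the derivative is non-negative, which means $h\ge0$.

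(b) Let $\Re\lambda>0$. By Lemma \ref{lem:roots} we have $|\omega|<c_*|k|$, and $-\bar\lambda$ is another root. Now $\partial_\lambda p$ is the product of the differences between $\lambda$ and the remaining roots, and one of these differences equals $2\,\Re\lambda$. Therefore
\[
|h|\le C\,|k|^{4r-1}\,\Re\lambda .
\]
In this range $Q\ge c|k|^{2r}$, and $Z/s$ is real with $Z/s\ge c|k|^{-2}$. Using \eqref{g2} and $\kappa\ge2|k|$ we find
\[
\Re g\ge(2cK-C)\,\frac{\Re\lambda}{|k|}.
\]

(c) At a zero $s$ of $Q$ we have $Q_1=\alpha Q'$ and $Q_2=|k|^2Q'$, and $Z$ has residue $1$. The residue of $g$ is thus
\[
\kappa\,\Bigl(\frac{h}{|k|^2\,(Q')^2}+K\,\frac\lambda s\Bigr).
\]
Since $|s|\ge c_*|k|$, Lemma \ref{lem:roots} shows that $\lambda$ is imaginary and $\lambda/s\ge c_0$. The first quotient is real, and it is bounded by a constant because $|Q'|\ge c|k|^{2r-1}$. The claim follows for large $K$.
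\qed\end{proof}

\subsection{Positivity}

The following lemma is the key to all later results.

\begin{lemma}\label{lem:pos}
For sufficiently large $K$, for $\Re s>0$ and all $k\in\R^{d-1}$,
\[
\pm\,\Re g(s,\lambda)\ \ge\ \kappa\,\Re Z\ \ge\ c\,\kappa\,\frac{\Re s}{R^2},
\]
with the plus sign for outgoing and the minus sign for incoming roots.
\end{lemma}

\begin{proof}
Let $k\ne0$. By Lemma \ref{lem:axis}, the function $f=g-\kappa Z$ satisfies conditions 1 and 2 of Lemma \ref{lem:herglotz}. It is bounded on the roots at infinity, by \eqref{g2} and $|\lambda|\le CR$. This proves the first inequality for outgoing roots, and the case $k=0$ follows by continuity. The second inequality is read off from the partial fractions of $Z$.

For incoming roots, apply this result to $(-1)^np(s,-\lambda,\eta)$, whose absorption symbol is $-g(s,-\lambda)$.
\qed\end{proof}

For simple characteristics there is a sharper bound, uniform in the frequency. It says that a wave is weakly damped only if it is slow in crossing the layer.

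\begin{lemma}\label{lem:strict}
Let $p$ be strictly hyperbolic and $K$ sufficiently large. Then every root satisfies
\[
\Re\lambda\cdot\Re g(s,\lambda)\ \ge\ c\,\Re s\qquad\text{for }\Re s>0 .
\]
\end{lemma}

\begin{proof}
As before, it suffices to consider outgoing roots and $k\ne0$. We write $\beta=\Re\lambda$.

(a) For $s=\mi\omega$ with $|\omega|\ge c_*|k|$, the roots are imaginary and simple, and $\partial_sp\ne0$. By compactness and homogeneity, $h\ge cR^{4r}$ at the outgoing ones. Lemma \ref{lem:axis} then gives $\Re g\ge c$ there, apart from the poles.

The minimum of $\Re g$ over the outgoing roots is superharmonic in $\Re s>0$, as in the proof of Lemma \ref{lem:herglotz}, and it is non-negative. It is therefore at least $c$ times the harmonic measure of $\{|\omega|\ge c_*|k|\}$. This yields
\begin{equation}\label{harm}
\Re g\ge c\,\gamma/R .
\end{equation}

(b) The value of $g$ does not change if $s,\lambda,k,\alpha$ are multiplied by the same positive number. If the lemma were false, there would thus be a sequence of points and of values of $\alpha$ with
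\begin{equation}\label{contra}
R=1,\qquad \beta\,\Re g=o(\gamma).
\end{equation}
Then $\beta\to0$ by \eqref{harm}, and $\gamma\to0$ by Lemma \ref{lem:roots}. Along a subsequence, $(s,\lambda,k)$ tends to a propagating mode $(\mi\omega_0,\mi\xi_0,k_0)$. Near this mode the equation $p=0$ defines an analytic function $s=s(\lambda,k)$, which is imaginary for imaginary $\lambda$. Put $\lambda'=\mi\,\Im\lambda$ and $s'=s(\lambda',k)$, and let $v$ be the group velocity at $(s',\lambda')$. Taylor's formula gives
\begin{equation}\label{taylor}
\gamma=v\beta+O(\beta^2).
\end{equation}
In particular, the limit $v_0$ of $v$ is non-negative.

(c) Suppose that $v_0>0$. Then $\lambda$ is an analytic function of $s$ on a half-disc about $\mi\omega_0$, with a radius independent of $\alpha$ and of $k$ near $k_0$. It is outgoing in the half-disc and imaginary on the diameter. The harmonic function $\Re g$ is non-negative in the half-disc. By \eqref{hv} and Lemma \ref{lem:axis} it is at least $c$ on the diameter, apart from the poles. Hence $\Re g\ge c$ near $\mi\omega_0$, with a smaller $c$. Since $\gamma\le C\beta$, this contradicts \eqref{contra}.

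(d) Suppose that $v_0=0$. Then $\mi\xi_0$ is a multiple root, so that $|\omega_0|<c_*|k_0|$. Moreover $\gamma\le|s-s'|=o(\beta)$. Near the limit point, for $\Re s\ge0$, we have $\kappa\ge c$, $|\Psi|\le2$ and $|\partial_s\Psi|\le C\kappa$. The functions $h/Q^2$ and $Z/s$ are analytic there, and $Z/s\ge c$ for imaginary $s$. Comparing \eqref{g2} at $(s,\lambda)$ and at $(s',\lambda')$ we obtain
\[
\Re g(s,\lambda)\ \ge\ \Re g(s',\lambda')-C\beta+cK\kappa\beta-o(\kappa\beta).
\]
By \eqref{hv} and Lemma \ref{lem:axis}, $\Re g(s',\lambda')$ equals $v$ times a factor between $c$ and $C$. By \eqref{taylor} it is thus at least $c\gamma/\beta-C\beta$. These constants depend neither on $K$ nor, by compactness, on the limit point. For large $K$ we conclude that $\Re g\ge c\gamma/\beta$, again contradicting \eqref{contra}.
\qed\end{proof}

From now on $K$ is fixed such that these lemmas apply, and constants may depend on $\alpha$.

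\section{Differential formulation of the layer}

\subsection{The layer equations}

Let $G=g(s,M)$ be the matrix obtained by substituting $M(s,\mi k)$ for $\lambda$ in \eqref{g}. For a bounded measurable profile $\sigma(x)\ge0$, the layer equation is
\begin{equation}\label{pml}
\partial_xU+MU+\sigma(x)\,GU=F .
\end{equation}
Reading $s$, $\eta$ and $|k|^2$ as $\partial_t$, $\partial_y$ and $-\Delta_y$, and noting that $Q'/s$ is a polynomial, we can write it as the system
\begin{equation}\label{local}
\begin{aligned}
\partial_xU+MU+\sigma(x)\,(\Phi_0+\Phi_1+\Phi_2)&=F,\\
Q\,\Phi_0&=K\kappa\,(Q'/s)\,MU,\\
QQ_1\,\Phi_1&=h(\partial_t,M,\partial_y)\,U,\\
QQ_2\,\Phi_2&=\alpha\,h(\partial_t,M,\partial_y)\,U .
\end{aligned}
\end{equation}
The auxiliary equations are hyperbolic in $(t,y)$ and contain no $x$-derivatives. They need to be solved only where $\sigma\ne0$. For elasticity all operators in \eqref{local} are differential operators. In Maxwell's case, the powers of $s^{-1}$ amount to additional ordinary differential equations in time.

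\subsection{Plane waves}

On crossing a layer with $\Sigma=\int\sigma\,dx$, a propagating plane wave is multiplied by a factor of modulus $e^{-\Sigma|\Re g|}$. By \eqref{hv} and Lemma \ref{lem:axis}, $\Re g$ has the sign of $v$, whatever the sign of the phase velocity, and
\[
|\Re g|\ \ge\ c\,|v|\,\Bigl(\frac{|\partial_sp|}{R^{n-1}}\Bigr)^2 .
\]
The right-hand side depends only on the direction of the wave. It vanishes only at grazing incidence, as in B\'erenger's layer, and in the directions in which sheets of the slowness surface meet.

For a constant profile we can verify the stability criterion of \cite{BFJ} directly.

\begin{lemma}
For constant $\sigma\ge0$, the function
\[
\Delta(s,\lambda,\eta)=(QQ_1Q_2)^N\det(\lambda-M-\sigma G)
\]
is a polynomial of degree $N(6r+2)$ in which $s^{N(6r+2)}$ has a non-zero coefficient. It has no zeros with $\Re s>0$ and imaginary $\lambda,\eta$. Thus the layer is hyperbolic in the sense of G\aa rding and has no growing plane waves.
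\end{lemma}

\begin{proof}
We have $\Delta=\prod_iQQ_1Q_2\,(\lambda-\lambda_i-\sigma g(s,\lambda_i))$, where $\lambda_i$ runs through the zeros of $P$. Each factor is a polynomial of degree at most $6r+2$ in $(s,\lambda,\lambda_i,\eta)$, and the product is symmetric in the $\lambda_i$. Hence $\Delta$ is a polynomial of degree at most $N(6r+2)$. For $\lambda=0$ and $\eta=0$, the values $g(s,\lambda_i)$ stay bounded as $s\to\infty$, so that the stated coefficient is $P(1,0,0)$. Finally, by Lemma \ref{lem:pos}, $\lambda_i+\sigma g(s,\lambda_i)$ is never imaginary for $\Re s>0$.
\qed\end{proof}

\subsection{Why higher powers of $M$ are needed}

Suppose that for some $(\omega,k)$ there are propagating modes $\xi_1<\xi_2<\xi_3$ whose group velocities are non-zero and alternate in sign. This occurs when a line parallel to the $\xi$-axis crosses a non-convex sheet of the slowness surface four times. Consider any symbol $g=a(s,k)\lambda+b(s,k)$ that is regular at $(\mi\omega,k)$.

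If $v\,\Re g<0$ for one of the three modes, then for small $\sigma>0$ the equation $\Re(\lambda+\sigma g)=0$ has a solution $s=\mi\omega+\gamma$ with
\[
\gamma=-\sigma v\,\Re g+O(\sigma^2)>0 ,
\]
and the layer is unstable. Otherwise the affine function $\xi\mapsto\Re g$ alternates weakly in sign at three points and so vanishes identically. Then none of the three waves is absorbed. For such media no affine symbol gives a stable absorbing layer.

\section{Stability of the layer and of its discretization}

\subsection{Matrix exponentials}

For $\Re s>0$, let $\Pi_+$ and $\Pi_-$ be the spectral projections of $M$ for the outgoing and the incoming roots. They commute with $M$ and $G$. For $a,b\ge0$ we put
\[
m(a,b)=\min\bigl\{a\,|\Re\lambda|+b\,|\Re g(s,\lambda)|\ :\ \lambda\text{ a root}\bigr\}.
\]

\begin{lemma}\label{lem:exp}
The matrices $M$, $G$ and $\Pi_\pm$ are polynomially bounded, and
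\[
m(a,b)\ge c\,(a+b)\,\Lambda^{-\mu},\qquad
\bigl\|e^{\mp(aM+bG)}\,\Pi_\pm\bigr\|\le C\Lambda^\mu\,e^{-m(a,b)/2}.
\]
\end{lemma}

\begin{proof}
The bound for $G$ follows from \eqref{g2} and $|Q|\ge\gamma^{2r}$. To bound $\Pi_+$, integrate the resolvent of $M$ over the boundary of a half-disc of radius $CR$, and use Cramer's rule and Lemma \ref{lem:roots}. The lower bound for $m$ follows from Lemmas \ref{lem:roots} and \ref{lem:pos}.

Let $X$ be the restriction of $\pm(aM+bG)$ to the range of $\Pi_\pm$. Its eigenvalues are $\pm(a\lambda+bg(s,\lambda))$. By Lemma \ref{lem:pos}, their real parts are at least $m=m(a,b)$. The Schur form gives (see \cite{VL})
\[
\|e^{-X}\|\le e^{-m}\sum_{j<N}\frac{(2\|X\|)^j}{j!}.
\]
Since $\|X\|\le C\Lambda^\mu m$, the powers of $m$ are absorbed by $e^{-m/2}$.
\qed\end{proof}

\subsection{Coercivity}

We now turn the positivity of $g$ into a matrix inequality that is independent of the profile. The matrix $S$ below is a symmetrizer in the sense of Kreiss \cite{Kre}. It is obtained by the construction of Narendra \& Balakrishnan \cite{NB} of a common Lyapunov function for commuting matrices. We write $\Re X=\frac12(X+X^*)$.

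\begin{lemma}\label{lem:coer}
There is a polynomially bounded Hermitian matrix $S(s,k)$ with
\[
\Re(SM)\ge I,\qquad\Re(SG)\ge I\qquad\text{for }\Re s>0 .
\]
Let $D$ be a skew-adjoint operator and $\sigma$ a bounded non-negative self-adjoint operator on a Hilbert space, both acting componentwise on $N$-vectors. Then
\begin{equation}\label{coer}
\Re\bigl\langle SU,(D+M+\sigma G)U\bigr\rangle\ \ge\ \|U\|^2
\end{equation}
for all $U$ in the domain of $D$, and $D+M+\sigma G$ has an inverse of norm at most $\|S\|$.
\end{lemma}

\begin{proof}
Put $X_\pm(a,b)=e^{\mp(aM+bG)}\Pi_\pm$ and
\[
S_\pm=\int_0^\infty\!\!\int_0^\infty X_\pm(a,b)^*X_\pm(a,b)\,da\,db .
\]
These matrices are polynomially bounded by Lemma \ref{lem:exp}. Integrating the derivative of the integrand with respect to $a$, we find
\[
\pm2\,\Re(S_\pm M)=\int_0^\infty X_\pm(0,b)^*X_\pm(0,b)\,db\ \ge\ \frac{\Pi_\pm^*\Pi_\pm}{2\|G\|},
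\]
because $|X_\pm(0,b)z|\ge e^{-b\|G\|}|\Pi_\pm z|$. The same holds with $M$ and $G$ exchanged. As $\Pi_+^*\Pi_++\Pi_-^*\Pi_-\ge\frac12I$, we may take
\[
S=8\max(\|M\|,\|G\|)\,(S_+-S_-).
\]

The matrices $S$, $M$ and $G$ commute with $D$ and $\sigma^{1/2}$. Hence $D$ does not contribute to \eqref{coer}, and the term with $\sigma$ is at least $\|\sigma^{1/2}U\|^2$. This proves \eqref{coer}, which shows that the operator is injective with closed range.

The matrix $S$ is invertible, and $\Re(S^{-1}M^*)=S^{-1}\Re(SM)S^{-1}$ is positive definite, as is $\Re(S^{-1}G^*)$. The same argument with $S^{-1}$ shows that the adjoint operator is injective. Hence the operator is onto.
\qed\end{proof}

\subsection{Stability and perfect matching}

Solutions are understood in the class of causal distributions that have a Laplace transform with values in $L_2$.

\begin{theorem}\label{thm:stab}
Assume {\rm(H)}. Let $x$ range over $\R$ or over a circle, and let $\sigma(x)\ge0$ be any bounded measurable profile. There are $C$ and $\mu$, independent of $\sigma$ and $T$, such that for every Laplace transformable $F$ with $\|F\|_{\mu,T}<\infty$, the system \eqref{local} has a unique solution, and
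\[
\|U\|_{0,T}+\sum_{j=0}^2\|\Phi_j\|_{0,T}\ \le\ C\,(1+T)^{2\mu}\,\|F\|_{\mu,T}.
\]
On $\R$ the layer is perfectly matched: if $F$ is supported in an $x$-interval on which $\sigma=0$, then $U$ coincides on this interval with the solution of \eqref{sys}.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:coer} with $D=\partial_x$. The inverse is analytic in $s$ and polynomially bounded, and the $\Phi_j$ are polynomially bounded multiples of $U$. Lemma \ref{lem:time} with $\gamma=1/T$ gives the estimate.

Since $M$ and $G$ commute, the homogeneous equation has the propagator
\[
E(x,x')=\exp\Bigl(-(x-x')M-G\int_{x'}^x\sigma\Bigr).
\]
Green's function on $\R$ is therefore
\begin{equation}\label{green}
\mathcal G(x,x')=\begin{cases}\phantom{-}E(x,x')\,\Pi_+,&x>x',\\ -E(x,x')\,\Pi_-,&x<x',\end{cases}
\end{equation}
which decays exponentially by Lemma \ref{lem:exp}. It does not depend on $\sigma$ if $\sigma$ vanishes between $x$ and $x'$.
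\qed\end{proof}

Perturbations in the auxiliary equations act on $U$ as $\sigma$ times a polynomially bounded force. They are covered by the same estimate, with an additional factor $1+\sup\sigma$.

The decaying solutions of the homogeneous layer equation on $x>0$ have as initial values precisely the range of $\Pi_+$, for every profile. The untruncated layer thus has the same Dirichlet-to-Neumann operator as the medium it replaces. It can be attached to any heterogeneous body in $x<0$ without changing the solution there.

\subsection{Full discretization}

As in \cite{BLS}, coercivity is inherited by standard discretizations. We make the following replacements in \eqref{local}.
\begin{enumerate}
\item The derivative $\partial_x$ becomes a skew-adjoint operator, and $\sigma$ a bounded non-negative self-adjoint operator. Examples are central differences, and the Galerkin method with continuous periodic elements on an arbitrary mesh.
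\item The derivatives $\partial_y$ become central differences or Fourier collocation derivatives, and $\Delta_y$ becomes the sum of their squares.
\item The derivative $\partial_t$ is discretized by convolution quadrature with symbol $\delta(\zeta)/\Delta t$, where $\delta$ is analytic with positive real part for $|\zeta|<1$, and $\delta(0)>0$. This includes BDF1, BDF2 and the trapezoidal rule.
\end{enumerate}

\begin{theorem}\label{thm:disc}
The fully discrete system has a unique solution. For $\Delta t\le T$ it satisfies the bound of Theorem \ref{thm:stab}, with the discrete derivatives and discrete $L_2$ norms. The constants are independent of the meshes, of $\Delta t$ and of $\sigma$.
\end{theorem}

\begin{proof}
Pass to generating functions in time and to the discrete Fourier transform in $y$. This gives the operator of Lemma \ref{lem:coer} with $s=\delta(\zeta)/\Delta t$ and a real vector $k$. It is invertible for $|\zeta|<1$. On the circle $|\zeta|=e^{-\Delta t/T}$, Harnack's inequality gives
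\[
\Re s\ \ge\ \frac{\delta(0)}{\Delta t}\,\frac{1-|\zeta|}{1+|\zeta|}\ \ge\ \frac{\delta(0)}{3T},
\]
so that $\Lambda\le C(1+T)^2|s|(1+|k|)$. Parseval's formula on this circle and causality complete the proof as in Lemma \ref{lem:time}.
\qed\end{proof}

\section{Error bound for the truncated layer}

\subsection{Two ways of closing the layer}

Let $\sigma$ be supported in $[0,L]$, and put $\Sigma=\int_0^L\sigma\,dx$. We consider two truncations.

With the \emph{periodic closure}, $x$ ranges over $(-\ell,L)$ with the end points identified. The physical region is $-\ell<x<0$, and one layer serves both of its sides.

With a \emph{wall}, $x$ ranges over $(-\infty,L)$ and we impose $\mathcal BU(L)=0$ with a constant matrix $\mathcal B$. The physical region is $x<0$. We assume that $\mathcal B$ maps the range of $\Pi_-$ bijectively onto its target space, with a polynomially bounded inverse. This is a condition on the original medium only.

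A clamped wall in elasticity satisfies this condition. To see this, let $z$ be in the range of $\Pi_-$, and let $(u,\tau)=e^{-xM}z$ for $x\le0$. Green's formula and the non-negativity of the strain energy give
\[
\gamma|s|^2\int_{-\infty}^0|u|^2\,dx\ \le\ |s|\,|u(0)|\,|\tau(0)| .
\]
After rescaling $x$ by $R$, the function $u$ solves a second-order differential equation with bounded coefficients. Hence
\[
|u(0)|^2+R^{-2}|\partial_xu(0)|^2\le CR\int_{-1/R}^0|u|^2\,dx .
\]
Together these inequalities yield $|z|\le C\Lambda^\mu|u(0)|$. The range of $\Pi_-$ has dimension $d$, because the zeros of $P(1,\cdot,0)$ come in pairs of opposite sign. So $z\mapsto u(0)$ is bijective.

\subsection{Error bound}

\begin{theorem}\label{thm:err}
Assume {\rm(H)}. With either closure, the truncated layer satisfies the stability bound of Theorem \ref{thm:stab}. Let $F$ be supported in the physical region, and let $e$ be the difference, in that region, between the solution with the truncated layer and the whole-space solution of \eqref{sys}. Then for every integer $j\ge1$ there are $C_j$ and $\mu_j$ such that
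\[
\|e\|_{0,T}\ \le\ C_j\,(1+T)^{2\mu_j}\,\Sigma^{-j}\,\|F\|_{\mu_j,T}.
\]
If $p$ is strictly hyperbolic, then
\[
\|e\|_{0,T}\ \le\ C\,(1+T)^{2\mu}\,\exp\Bigl(-c\,\frac{L\Sigma}{T}\Bigr)\,\|F\|_{\mu,T}.
\]
All constants are independent of $\sigma$, $L$, $\ell$ and $T$.
\end{theorem}

\begin{proof}
We first show that, in the Laplace--Fourier domain, the operator $\mathcal E:F\mapsto e$ satisfies
\begin{equation}\label{E}
\|\mathcal E(s,k)\|\le C\Lambda^\mu\,e^{-m(L,\Sigma)/4}.
\end{equation}

(a) For the periodic closure, stability is contained in Theorem \ref{thm:stab}. Extend $\sigma$ periodically. Green's function on the circle is then
\[
\sum_{j\in\mathbb Z}\mathcal G\bigl(x,x'+j(\ell+L)\bigr),
\]
with $\mathcal G$ from \eqref{green}. For $x$ and $x'$ in the physical region, the term $j=0$ is the exact Green's function. In every other term, the distance $a$ between the two arguments is at least $L$, and the integral $b$ of $\sigma$ between them is at least $\Sigma$. Thus
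\[
m(a,b)\ge\tfrac12m(L,\Sigma)+\tfrac12m(a,0).
\]
By Lemma \ref{lem:exp}, the integral of $e^{-m(a,0)/4}$ over $a>0$ is polynomially bounded. Schur's test now gives \eqref{E}.

(b) For the wall, extend $\sigma$ and $F$ by zero, and let $U^\infty$ be the solution on $\R$. The unique solution of the truncated problem is
\[
U(x)=U^\infty(x)+E(x,L)z,\qquad z=\Pi_-z,\quad\mathcal Bz=-\mathcal BU^\infty(L).
\]
By \eqref{green}, Lemma \ref{lem:exp} and the assumption on $\mathcal B$, we have $|z|\le C\Lambda^\mu\|F\|$. The $L_2$ norm of $E(\cdot,L)\Pi_-$ is polynomially bounded as well, and stability follows from Lemma \ref{lem:time}.

If $F$ is supported in $x<0$, then $U^\infty$ is the exact solution there, so that $e(x)=E(x,L)z$. For $x<0$ we have $m(L-x,\Sigma)\ge m(L,\Sigma)+m(-x,0)$, and Lemma \ref{lem:exp} gives \eqref{E}.

(c) In general $m(L,\Sigma)\ge c\,\Sigma\Lambda^{-\mu}$, and hence $e^{-m(L,\Sigma)/4}\le C_j\,\Sigma^{-j}\Lambda^{j\mu}$. Lemma \ref{lem:time} with $\gamma=1/T$ yields the first error bound.

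(d) If $p$ is strictly hyperbolic, then Lemma \ref{lem:strict} and the inequality of the arithmetic and geometric means give
\[
\tfrac14\,m(L,\Sigma)\ge\sqrt{c'L\Sigma\gamma}
\]
with some $c'>0$. Choose $\gamma=\max\{1/T,\ c'L\Sigma/(4T^2)\}$. Then
\[
\gamma T-\sqrt{c'L\Sigma\gamma}\ \le\ 2-\frac{c'L\Sigma}{4T},
\]
and Lemma \ref{lem:time} yields the second error bound.
\qed\end{proof}

All frequency-domain estimates above hold for each fixed $k$. The theorems therefore remain valid when the problem is periodic in $y$, in which case the periodic closure gives a bounded computational domain.

\end{document}
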